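# The mapping class group of the sphere minus a Cantor set is co-Hopfian

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S$ be the sphere minus a Cantor set. We prove that every nontrivial homomorphism from $\mathrm{Map}(S)$ to the mapping class group of a surface of finite genus is an isomorphism induced by a homeomorphism. In particular, $\mathrm{Map}(S)$ is co-Hopfian. The proof starts from the rigidity of torsion that underlies Nielsen realization for infinite-type surfaces.

## 1. Introduction

Surfaces are connected, orientable and without boundary. $\mathrm{Map}(M)$ is the group of isotopy classes of orientation-preserving homeomorphisms of $M$. A group is *co-Hopfian* if every injective endomorphism is surjective, and *Hopfian* if every surjective endomorphism is injective.

### Previous results

Mapping class groups of sufficiently complicated finite-type surfaces are co-Hopfian, by Ivanov–McCarthy [IM] and Bell–Margalit [BM]. The question for infinite-type surfaces was posed in [AIM, Problem 4.5] and [AV, Question 5.2]. The closest known results are these.

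- Bavard, Dowdall and Rafi [BDR] proved that *isomorphisms* between mapping class groups of infinite-type surfaces are induced by homeomorphisms.
- Aramayona, Leininger and McLeay [ALM] showed that the co-Hopfian property can fail. Their examples are the once-punctured Loch Ness monster and the once-punctured torus minus a Cantor set. Their rigidity theorem concerns pure mapping class groups in positive genus, and assumes that Dehn twists are sent to Dehn twists.
- Aramayona, de Pool, Skipper, Tao, Vlamis and Wu [A+] proved rigidity of continuous *epimorphisms* for a class of infinite-genus surfaces without planar ends. They deduced that the mapping class group of the blooming Cantor tree is Hopfian.

To my knowledge, no infinite-type surface was known to have a co-Hopfian mapping class group.

### New results

Let $K\subset S^2$ be a Cantor set, let $S=S^2\setminus K$, and let $\Gamma=\mathrm{Map}(S)$.

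**Theorem A.** *Let $M$ be a surface of finite genus, with any space of ends, and let $\varphi\colon\Gamma\to\mathrm{Map}(M)$ be a nontrivial homomorphism. Then there is a homeomorphism $h\colon S\to M$, possibly orientation-reversing, such that $\varphi(g)=hgh^{-1}$ for all $g\in\Gamma$.*

**Corollary B.** *Every nontrivial endomorphism of $\Gamma$ is an automorphism. In particular, $\Gamma$ is co-Hopfian and Hopfian.*

The corollary fails if one adds punctures to $S$, and the theorem fails for targets of infinite genus.

**Theorem C.**

1. *Let $M$ be a closed surface of any genus $g\ge0$, minus a Cantor set and a nonempty finite set of further points. Then $\mathrm{Map}(M)$ is not co-Hopfian.*
2. *$\Gamma$ embeds in the mapping class group of some surface of infinite genus.*

The case of genus one with one puncture in part 1 is due to [ALM].

### Method

Afton, Calegari, Chen and Lyman [ACCL] study periodic behaviour by passing to invariant finite-type subsurfaces and applying Nielsen realization there. A periodic class is then determined by its action on one pair of pants. We apply this idea to a "half rotation" in $\Gamma$, which has infinite order but looks periodic on both sides of a curve. This forces the image of a shift to have north–south dynamics (§§3–4), and gives an equivariant copy of $K$ among the ends of $M$.

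The main remaining difficulty is to exclude other ends. We show that an extra end would force $3m$ curves, with bounded pairwise intersection numbers, to cut a sphere into at least $m^3$ pieces (§6). We finish with Ivanov's strategy of building an isomorphism of curve complexes (§7).

## 2. Preliminaries

A *curve* is an isotopy class of simple closed curves bounding neither a disc nor a once-punctured disc. Two curves *cross* if their geometric intersection number $i(\cdot,\cdot)$ is positive. They are *disjoint* if they are distinct and do not cross. We use standard finite-type facts from [FM], together with the following results.

**(T1)** [ACCL, Theorem 2 and Proposition 9] A finite subgroup of the mapping class group of an infinite-type surface is realized by isometries of a complete hyperbolic metric. A finite-order class that fixes each of three distinct curves cobounding a pair of pants is trivial. The second statement holds for punctured finite-type surfaces by the same proof, using classical Nielsen realization.

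**(T2)** [Ma] Every homomorphism from $\Gamma$ to a separable topological group is continuous. Mapping class groups carry the quotient of the compact-open topology.

**(T3)** [CC2, Theorem 2.1 and Corollary 2.2] Every proper normal subgroup of $\Gamma$ acts trivially on $K$. Every homomorphism from $\Gamma$ to a countable group is trivial.

**(T4)** [BDR, HMV1, HMV2] An isomorphism between the curve complexes of infinite-type surfaces is induced by a homeomorphism. A mapping class of an infinite-type surface that fixes every curve is trivial.

### Discs

From now on, a *disc* in the source sphere means a closed disc $D$ whose boundary misses $K$ and has points of $K$ on both sides. Discs are taken up to isotopy relative to $K$. We use the following notation.

- $D^c$ is the closure of the complement of $D$.
- $G_D\le\Gamma$ consists of the classes with a representative supported in $D$.
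- $D<D'$ means that $D\subset D'$ and $D\ne D'$, so that $D'\setminus D$ meets $K$.
- $D$ and $D'$ are *separated* if $D<D'^c$.
- A *partition* is a finite family of at least three pairwise disjoint discs covering $K$.

There are partitions by discs of arbitrarily small diameter. The classification of surfaces gives the following.

**(D1)** $\Gamma$ is transitive on ordered pairs of distinct points of $K$, and on pairs $D<D'$. The group $G_D$ is transitive on $D\cap K$.

**(D2)** If $g\in\Gamma$, $B<D$ and $gB<D$, then some $h\in G_D$ agrees with $g$ on $B$. That is, $h^{-1}g\in G_{B^c}$.

Until the end of §7, fix $\varphi$ as in Theorem A. By (T3), $M$ has infinite type. We let $\Gamma$ act on curves and ends of $M$ through $\varphi$, and usually omit $\varphi$ from the notation.

Stabilizers of oriented curves are open in $\mathrm{Map}(M)$. Discs of sufficiently small diameter miss any given compact subset of $S$. Thus (T2) gives:

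**(C)** Given finitely many oriented curves of $M$, the group $G_D$ fixes all of them whenever $D$ has sufficiently small spherical diameter.

### A model for $K$

On the Riemann sphere put
$$r(z)=e^{2\pi i/3}z,\qquad t(z)=z/2,\qquad \sigma(z)=1/z.$$
Choose a Cantor set $C\subset(1,2)$ invariant under $z\mapsto2/z$. We may assume that
$$K=\{0,\infty\}\cup\bigcup_{j,k\in\mathbb Z}r^jt^kC.$$
Then $r,t,\sigma\in\Gamma$, with $rt=tr$ and $\sigma t\sigma^{-1}=t^{-1}$. By (T3), $\varphi(r)$ has order three.

Let $\Delta_0$ be the closed unit disc and put $\Delta_k=t^k\Delta_0$. As $k\to+\infty$, the discs $\Delta_k$ shrink to $0$ and the discs $\Delta_{-k}^c$ shrink to $\infty$.

## 3. Torsion forces the shift to displace every curve

Call a finite set of curves *connected* if any two of its members are joined by a sequence of members in which consecutive terms cross.

**Lemma 3.1.** *Let $f\in\mathrm{Map}(M)$ permute a finite connected set $\mathcal B$ of curves. Suppose that $f$ fixes each of three distinct members of $\mathcal B$ that cobound a pair of pants $P$. Then $f$ fixes every member of $\mathcal B$.*

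*Proof.* The set $\mathcal B$ fills a connected finite-type subsurface $F$, which $f$ preserves up to isotopy. Every curve contained in $P$ is isotopic to a component of $\partial P$, and so crosses a member of $\mathcal B$. Hence no component of $\partial F$ lies in $P$, and $P\subset F$.

The class induced by $f$ on the interior of $F$ permutes a finite filling set of curves, so it has finite order. By (T1) it is trivial. ∎

**Proposition 3.2.** *For any curves $c,d$ of $M$, the curves $t^kc$ and $d$ are disjoint whenever $|k|$ is sufficiently large.*

*Proof.* Let $a\in G_{\Delta_0}$ agree with $r$ on $\Delta_0$, except in a thin boundary collar missing $K$, where the rotation angle decreases to zero. Then $b=r^{-1}a$ belongs to $G_{\Delta_0^c}$.

Choose a finite, connected, $r$-invariant set $\mathcal A$ of curves of $M$ containing $c$, $d$, and three distinct curves that cobound a pair of pants. To obtain one, take the $r$-orbits of these five curves and add the $r$-orbit of a curve crossing all of their members.

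By (C), the elements $t^kat^{-k}$ and $t^{-l}bt^l$ fix every member of $\mathcal A$ for all large $k,l$. Therefore:

- $a$ fixes every member of $t^{-k}\mathcal A$;
- $a$ agrees with $r$ on every member of $t^l\mathcal A$.

Since $r$ commutes with $t$, the set $t^l\mathcal A$ is $r$-invariant. Thus $a$ permutes $\mathcal B=t^{-k}\mathcal A\cup t^l\mathcal A$.

Suppose that a member of $t^{-k}\mathcal A$ crosses or equals a member of $t^l\mathcal A$. Then $\mathcal B$ is connected, and Lemma 3.1 shows that $a$ fixes all its members. Hence $r$ fixes every member of $t^l\mathcal A$. By (T1), $\varphi(r)=1$, a contradiction.

So $t^{k+l}c$ and $d$ are disjoint for all large $k,l$. Exchanging $c$ and $d$ gives the statement for negative powers. ∎

**Corollary 3.3.** *$M$ has genus zero.*

*Proof.* If $M$ has genus $g$, it contains $g$ mutually disjoint pairs of curves, each pair meeting once. Together with their images under a high power of $t$, they form $2g$ such pairs. Hence $2g\le g$. ∎

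## 4. An equivariant copy of $K$ among the ends

Write $M=\Sigma\setminus E$, where $\Sigma$ is a sphere and $E$ is the space of ends. The set $E$ is infinite, compact and totally disconnected. By (T1), we can fix a hyperbolic metric on $M$ in which $\varphi(r)$ is represented by an isometry $R$ of order three. We identify curves of $M$ with their geodesic representatives.

A *cap* is a closed disc in $\Sigma$ bounded by such a geodesic. The other cap with the same boundary as $W$ is denoted $W^c$. We have $V\subset W$ if and only if $i(\partial V,\partial W)=0$ and $V\cap E\subset W$. Thus $\Gamma$ acts on caps, preserving inclusion and complementation, compatibly with its action on $E$. Property (C) applies to caps.

**Lemma 4.1.** *There are a cap $W_0$ and an integer $q>0$ with $t^qW_0\subsetneq W_0$.*

*Proof.* The map $R$ extends to $\Sigma$. By Kerékjártó's theorem it is conjugate to a rotation. Call its two fixed points north and south.

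In $\Sigma/\langle R\rangle$, choose a simple closed curve that separates the two poles, misses the image of $E$, and has at least two points of that image on each side. Its preimage defines an $r$-invariant curve $c$ of $M$.

By Proposition 3.2, there is $N>0$ such that the curves $c_j=t^{jN}c$, $j\in\mathbb Z$, are pairwise disjoint. Each geodesic $c_j$ is $R$-invariant. Since $R$ has order three, it preserves both sides of $c_j$ and fixes no point of $c_j$. By Brouwer's theorem, $c_j$ separates the poles.

Let $U_j$ be the northern cap of $c_j$. The caps $U_j$ are pairwise nested, whereas a northern cap and a southern cap are never nested. So either $t^NU_j=U_{j+1}$ for all $j$, or $t^NU_j=U_{j+1}^c$ for all $j$. In both cases $t^{2N}U_0=U_2$. Take $q=2N$, and take $W_0$ to be $U_0$ or $U_0^c$ as appropriate. ∎

Replace $t$ by $t^q$, and redefine $\Delta_k=t^k\Delta_0$ accordingly. Thus $tW_0\subsetneq W_0$, and we still have $\sigma t\sigma^{-1}=t^{-1}$.

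**Lemma 4.2.** *There are distinct points $e_+,e_-\in E$ with*
$$E\cap\bigcap_k t^kW_0=\{e_+\},\qquad E\cap\bigcap_k t^kW_0^c=\{e_-\}.$$
*If $V,W$ are caps with $e_-\notin V$ and $e_+\in W$, then $t^kV\subset W$ for all large $k$.*

*Proof.* We first show that any curve $c$ misses the cap $t^kW_0$ for large $k$. Choose a curve $d$ crossing both $c$ and $\partial W_0$. For large $k$, both $c$ and $d$ miss $\partial(t^kW_0)$. The curve $d$ has points outside $W_0$, so it lies outside $t^kW_0$. Since $c$ meets $d$, so does $c$.

The first displayed intersection is nonempty by compactness. Any two points of $E$ are separated by a curve, so they cannot both lie in all the connected sets $t^kW_0$. This defines $e_+$. The same argument for $t^{-1}$ and $W_0^c$ defines $e_-$. The two points lie on opposite sides of $\partial W_0$.

For large $j$, the connected set $t^jW_0$ contains $e_+$ and misses $\partial W$, so it lies in $W$. Similarly $t^{-j}W_0^c\subset V^c$. Hence $t^kV\subset t^{k-j}W_0\subset W$ for $k\ge2j$. ∎

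In particular, $t^kx\to e_+$ for $x\in E\setminus\{e_-\}$, and $t^{-k}x\to e_-$ for $x\in E\setminus\{e_+\}$. Since $\sigma$ conjugates $t$ to $t^{-1}$ and $E$ is infinite, $\sigma e_+=e_-$.

**Lemma 4.3.** *There is a $\Gamma$-equivariant injection $K\to E$ sending $0$ to $e_+$ and $\infty$ to $e_-$.*

*Proof.* Fix $m$. By (C), the group $t^{-k}G_{\Delta_m^c}t^k=G_{\Delta_{m-k}^c}$ fixes $W_0$ for large $k$. So $G_{\Delta_m^c}$ fixes $t^kW_0$ for all large $k$, and therefore fixes $e_+$.

Now let $g\in\Gamma$ fix $0$. Given $k$, choose $j$ so large that $G_{\Delta_j}$ fixes $t^kW_0$. Choose $m$ with $\Delta_m<\Delta_j$ and $g\Delta_m<\Delta_j$. By (D2) there is $h\in G_{\Delta_j}$ with $h^{-1}g\in G_{\Delta_m^c}$. Thus
$$ge_+=he_+\in t^kW_0.$$
As $k$ was arbitrary, $ge_+=e_+$.

Hence $g\cdot0\mapsto ge_+$ is a well-defined equivariant map $K\to E$. It sends $\infty=\sigma(0)$ to $e_-\ne e_+$. Since $\Gamma$ is 2-transitive on $K$, the map is injective. ∎

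From now on we regard $K$ as a subset of $E$.

## 5. Caps supported in discs

For a cap $V$ and a disc $D$, write $V\prec D$ if
$$G_{D^c}\text{ fixes }V\qquad\text{and}\qquad V\cap K\subset D.$$
This relation is $\Gamma$-invariant, and $V\prec D\subset D'$ implies $V\prec D'$.

For $D<D'$, a *$(D,D')$-cap* is a cap $W$ with $W\prec D'$ and $W^c\prec D^c$. Such a cap contains $D\cap K$, and is fixed by both $G_D$ and $G_{D'^c}$.

**Lemma 5.1.**

1. *For every pair $D<D'$ there is a $(D,D')$-cap.*
2. *If $D,D'$ are separated, $V\prec D$ and $V'\prec D'$, then $V\subset V'^c$.*

*Proof.* (1) For large $j$, both $G_{\Delta_j}$ and $G_{\Delta_{-j}^c}$ fix $W_0$. Since $0\in W_0$ and $\infty\in W_0^c$, (D1) gives
$$\Delta_j\cap K\subset W_0,\qquad \Delta_{-j}^c\cap K\subset W_0^c.$$
So $W_0$ is a $(\Delta_j,\Delta_{-j})$-cap. The general case follows by transitivity on pairs $D<D'$.

(2) By (D1), assume that $D=\Delta_1$ and $D'=\Delta_0^c$. Then $\infty\notin V$ and $0\in V'^c$. By Lemma 4.2, $t^kV\subset V'^c$ for some $k>0$.

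By (D2), there is $h\in G_{\Delta_0}$ with $h^{-1}t^k\in G_{\Delta_1^c}$. The latter group fixes $V$, so $hV=t^kV\subset V'^c$. But $h\in G_{D'^c}$ fixes $V'$. Hence $V\subset V'^c$. ∎

## 6. There are no other ends

**Proposition 6.1.** $E=K$.

*Proof.* Suppose that $x\in E\setminus K$. Call a disc $D$ *heavy* if $x\in V$ for some cap $V\prec D$, and *light* otherwise. We record three properties.

**(L1)** A subdisc of a light disc is light. This is immediate from the definition.

**(L2)** Of two separated discs, at least one is light. This follows from Lemma 5.1(2), because $x$ lies on the boundary of no cap.

**(L3)** Every disc of sufficiently small diameter is light.

To prove (L3), let $p=g\cdot0\in K$, and choose $j$ such that $W_0$ is a $(\Delta_j,\Delta_{-j})$-cap. Since $g^{-1}x\ne0$, for large $k$ we have
$$x\in(gt^kW_0)^c\prec(g\Delta_{j+k})^c.$$
By (L2), the disc $g\Delta_{j+k+1}$ is light. Thus the interiors of light discs cover $K$. Now (L3) follows from compactness and (L1).

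An *equator* is an oriented Jordan curve $J\subset S^2$ containing $K$. Its *gaps*, the components of $J\setminus K$, form a countable dense cyclic order. We label them in order by $\mathbb Q/\mathbb Z$. For rationals $u<v<u+1$, let $[u,v]$ be the disc whose boundary crosses $J$ exactly twice, in the gaps $u$ and $v$, and which contains the arc from $u$ to $v$. It is well defined up to isotopy, and $[u,v]^c=[v,u+1]$.

A *necklace* of length $n\ge3$ consists of an equator, rationals
$$u_1<\dots<u_n<u_{n+1}=u_1+1,$$
and a rational *margin* $\varepsilon>0$, such that every $[u_i-\varepsilon,u_{i+1}+\varepsilon]$ is a light disc. By (L1), the margin can always be decreased.

**Step 1: a necklace exists.** By (L3) there is a partition $D_1,\dots,D_n$ into light discs. With indices taken cyclically, join $D_i$ to $D_{i+1}$ by two parallel bands. Prolong each band into $D_i$ and $D_{i+1}$ so that it captures a nonempty clopen piece of $K$ at each end. We can arrange that:

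- the resulting $2n$ discs are pairwise disjoint;
- each meets the two discs it joins in one half-disc apiece, and misses the other $D_j$;
- each $D_i$ contains points of $K$ outside all of them.

By (L2), one of the two prolonged bands from $D_i$ to $D_{i+1}$ is light. Call it $B_i$.

The discs $D_1,B_1,\dots,D_n,B_n$ form a cyclic chain. Their boundaries cut their union into cells, each meeting $K$ in a Cantor set or not at all. Draw a Jordan curve passing once through each cell in turn. Since planar Cantor sets are tame, we can alter it inside the cells so that it contains $K$.

For this equator, every disc of the chain has the form $[u,v]$. Consecutive intervals overlap in nondegenerate intervals, because consecutive discs share points of $K$. Choosing one rational in the interior of each overlap, and a small margin, gives a necklace.

**Step 2: a necklace of length three exists.** Take a necklace of length $n\ge4$. Assume that $2\varepsilon<u_{i+1}-u_i$ for all $i$, and put $\delta=\varepsilon/3$. The discs
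$$P=[u_1+\delta,u_3-\delta],\qquad Q=[u_3+\delta,u_{n+1}-\delta]$$
are separated, so one of them is light.

If $P$ is light, then $u_1+2\delta,\ u_3-2\delta,\ u_4,\dots,u_n$ is a necklace of length $n-1$ with margin $\delta$. If $Q$ is light, then $u_1-2\delta,\ u_2,\ u_3+2\delta$ is a necklace with margin $\delta$. The claim follows by induction.

**Step 3: three independent shifts.** Fix a necklace of length three, and set $u_{i+3}=u_i+1$. For $i=1,2,3$, choose a strictly increasing sequence of rationals $(v_{i,k})_{k\in\mathbb Z}$ that tends to $u_{i+1}$ as $k\to-\infty$ and to $u_{i+2}$ as $k\to+\infty$. Put
$$A_{i,k}=[u_i,v_{i,k}].$$

Some order-preserving bijection of $\mathbb Q\cap(u_{i+1},u_{i+2})$ sends each $v_{i,k}$ to $v_{i,k+2}$. It is induced by a homeomorphism of $(J,K)$ supported on the corresponding arc. Extending this homeomorphism to the sphere gives
$$g_i\in G_{[u_{i+1},u_{i+2}]}\qquad\text{with}\qquad g_iA_{i,k}=A_{i,k+2}.$$
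The elements $g_1,g_2,g_3$ have disjoint supports, so they commute.

Let $V_i$ be an $(A_{i,0},A_{i,1})$-cap. We have
$$[u_i,u_{i+1}]\subset A_{i,0},\qquad [u_{i+2},u_{i+3}]\subset A_{i,1}^c.$$
Therefore
$$g_jV_i=V_i\qquad(j\ne i).\tag{1}$$

The cap $g_i^kV_i$ is an $(A_{i,2k},A_{i,2k+1})$-cap. Apply Lemma 5.1(2) to the separated discs $A_{i,2k+1}$ and $A_{i,2k+2}^c$. This gives
$$g_i^kV_i\subset g_i^{k+1}V_i.\tag{2}$$

For $k\ll0$, the disc $A_{i,2k+1}$ lies in $[u_i-\varepsilon,u_{i+1}+\varepsilon]$. It is therefore light, and $x\notin g_i^kV_i$.

For $k\gg0$, the disc $A_{i,2k}^c$ lies in $[u_{i+2}-\varepsilon,u_{i+3}+\varepsilon]$. It is therefore light, and $x\in g_i^kV_i$.

Replacing $V_i$ by a translate under a power of $g_i$ preserves (1) and (2). So we may assume that
$$x\in g_i^kV_i\iff k\ge0.\tag{3}$$

**Step 4: counting regions.** Let $I=\max_{i\ne j}i(\partial V_i,\partial V_j)$. For $m\ge1$, consider the geodesics
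$$\partial(g_i^kV_i),\qquad i=1,2,3,\quad1\le k\le m.$$
By (2), two of these with the same index $i$ do not cross. For $i\ne j$, commutativity and (1) show that $g_i^kg_j^l$ sends the pair $(V_i,V_j)$ to $(g_i^kV_i,g_j^lV_j)$. So there are at most $3Im^2$ crossings in total.

Add the geodesics to $\Sigma$ one at a time, omitting any repetitions. A geodesic that meets the earlier ones in $s$ points creates at most $s+1$ new regions. Hence their complement has at most
$$1+3m+3Im^2$$
components.

On the other hand, (1) and (3) give
$$g_1^{k_1}g_2^{k_2}g_3^{k_3}x\in g_i^kV_i\iff k\ge k_i.$$
So the $m^3$ points with $1\le k_1,k_2,k_3\le m$ lie in distinct components. This is impossible for large $m$. ∎

## 7. Proof of Theorem A

We now know that $E=K$. We first attach a canonical cap to each disc.

**Lemma 7.1.** *There is a $\Gamma$-equivariant map $D\mapsto D^*$ from discs to caps such that*
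$$D^*\cap K=D\cap K,\qquad (D^c)^*=(D^*)^c,\qquad D<D'\Rightarrow D^*\subsetneq D'^*.$$

*Proof.* Say that a cap $V$ is *strictly inside* $D$ if $V\prec B$ for some $B<D$. If $V$ is strictly inside $D$ and $V'$ is strictly inside $D^c$, then $V\subset V'^c$ by Lemma 5.1(2). Equality is impossible, since $V\cup V'$ does not contain $K$. Hence $V\cap V'=\varnothing$.

We claim that there is a unique cap $D^*$ that contains every cap strictly inside $D$, and whose complementary cap contains every cap strictly inside $D^c$.

Choose $B_1,B_2<D$ that together cover $D\cap K$ and share a point of $K$. Choose $B_i<B_i'<D$, and let $X$ be the union of a $(B_1,B_1')$-cap and a $(B_2,B_2')$-cap. Then $X$ is compact and connected, and contains $D\cap K$. Construct $X'$ from $D^c$ in the same way.

The continua $X$ and $X'$ are disjoint, and their union contains $E$. The region between them is an open annulus contained in $M$. So the simple closed curves separating $X$ from $X'$ form a single isotopy class $c$ in $M$. Let $D^*$ be the cap bounded by $c$ that contains $D\cap K$.

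Let $V$ be any cap strictly inside $D$. It contains a point of $E=K$, so it meets $X$. Thus $X\cup V$ is a continuum disjoint from $X'$. A simple closed curve separating these two continua represents $c$, so $V\subset D^*$. The same argument applies to $D^c$. Conversely, the boundary of any cap with the claimed property separates $X$ from $X'$. This proves the claim.

Uniqueness gives equivariance and $(D^c)^*=(D^*)^c$. By construction, $D^*\cap K=D\cap K$. Since $G_{D^c}$ fixes $D$, it fixes $D^*$, so $D^*\prec D$. If $D<D'$, then $D^*$ is strictly inside $D'$, and therefore $D^*\subsetneq D'^*$. ∎

We obtain an equivariant map $\lambda$ from curves of $S$ to curves of $M$ by setting $\lambda(\partial D)=\partial D^*$. It sends disjoint curves to disjoint curves.

For a partition $\mathcal D=(D_1,\dots,D_n)$, the caps $D_i^*$ are pairwise disjoint and cover $E$. Hence
$$F_{\mathcal D}=S^2\setminus\bigcup_iD_i\subset S,\qquad F_{\mathcal D}^*=\Sigma\setminus\bigcup_iD_i^*\subset M$$
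are both homeomorphic to the $n$-punctured sphere, with punctures labelled $1,\dots,n$. By Lemma 7.1, $\lambda$ sends each curve of $F_{\mathcal D}$ to a curve of $F_{\mathcal D}^*$ that divides the punctures in the same way.

**Lemma 7.2.** *If $n\ge5$, there is a homeomorphism $F_{\mathcal D}\to F_{\mathcal D}^*$ that induces $\lambda$ on the curves of $F_{\mathcal D}$.*

*Proof.* For the moment allow any $n\ge3$, and write $F,F^*$ for the two surfaces. The subgroup of $\Gamma$ permuting the $D_i$ has restriction homomorphisms $\rho$ to $\mathrm{Map}(F)$ and $\rho^*$ to $\mathrm{Map}(F^*)$. The map $\rho$ is onto. We claim that
$$\ker\rho\subset\ker\rho^*.\tag{4}$$

If $\rho(g)=1$, then $\rho^*(g)$ fixes every puncture, and fixes $\lambda\gamma$ for every curve $\gamma$ of $F$. For $n=3$ this proves (4). For $n\ge4$, choose for each pair of punctures one curve $\gamma$ enclosing exactly that pair. The curves $\lambda\gamma$ fill $F^*$, because any curve of $F^*$ is crossed by one that encloses a puncture from each of its sides. So $\rho^*(g)$ has finite order. A finite-order class of a punctured sphere fixing three punctures is trivial. This proves (4).

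We therefore have a homomorphism $\theta\colon\mathrm{Map}(F)\to\mathrm{Map}(F^*)$ for which $\lambda$ is equivariant. Now assume that $n\ge5$.

*Half-twists go to odd powers of half-twists.* Let $\gamma=\partial B$ be a curve of $F$, where $B$ contains exactly two of the $D_i$. The half-twist $H_\gamma$ equals $\rho(g)$ for some $g\in G_B$. Apply (4) to the partition in which $B$ replaces those two discs. It shows that $\theta(H_\gamma)$ is trivial on the part of $F^*$ outside $B^*$. It also exchanges the two punctures inside $B^*$. Hence
$$\theta(H_\gamma)=H_{\lambda\gamma}^{\,k}$$
for an odd integer $k$. All the $H_\gamma$ are conjugate, so $k$ does not depend on $\gamma$.

*The standard chain is preserved.* Join the punctures of $F$ in order by an embedded path. Let $\gamma_i$ bound a regular neighbourhood of its $i$th arc. The half-twists $H_{\gamma_i}$ generate $\mathrm{Map}(F)$, and consecutive ones satisfy the braid relation.

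The curves $\gamma_i,\gamma_{i+1}$ lie in a disc $B$ containing $D_i,D_{i+1},D_{i+2}$ and missing the other $D_j$. So $\lambda\gamma_i,\lambda\gamma_{i+1}$ lie in the four-punctured sphere associated with the partition $(D_i,D_{i+1},D_{i+2},B^c)$. They cross, because of the way they divide the punctures. Write their intersection number as $2d$, with $d\ge1$.

Use the standard homomorphism from the mapping class group of this four-punctured sphere to $\mathrm{PSL}_2(\mathbb Z)$. In a suitable real basis, the $k$th powers of the two half-twists become
$$U=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad L=\begin{pmatrix}1&0\\-s&1\end{pmatrix},\qquad s=kd\ne0.$$
We compute
$$ULU=\begin{pmatrix}1-s^2&2s-s^3\\-s&1-s^2\end{pmatrix},\qquad LUL=\begin{pmatrix}1-s^2&s\\s^3-2s&1-s^2\end{pmatrix}.$$
The braid relation $ULU=\pm LUL$ forces $s^2=1$. Thus $k=\pm1$ and $i(\lambda\gamma_i,\lambda\gamma_{i+1})=2$.

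Nonconsecutive curves $\lambda\gamma_i$ are disjoint. So the arcs enclosed by the curves $\lambda\gamma_i$ form an embedded path through the punctures of $F^*$. There is therefore a homeomorphism $f\colon F\to F^*$ with $f\gamma_i=\lambda\gamma_i$ for all $i$. Composing with a reflection in the path if necessary, we can make $f$ preserve orientation exactly when $k=1$. Then $\theta$ is conjugation by $f$, since the two agree on generators.

Finally, let $\gamma$ be any curve of $F$. The curve $\lambda\gamma$ is fixed by $\theta(\mathrm{Stab}(\gamma))=\mathrm{Stab}(f\gamma)$. This group fixes no curve other than $f\gamma$, since it contains the twists about $f\gamma$ and about all curves disjoint from $f\gamma$. Hence $\lambda\gamma=f\gamma$. ∎

*Completion of the proof.* Any two curves of $S$ are curves of some $F_{\mathcal D}$ with $n\ge5$. By Lemma 7.2, $\lambda$ is injective and preserves intersection numbers.

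To prove surjectivity, let $c$ be a curve of $M$. Each $p\in K$ lies in a disc $D$ such that $D^*$ is contained in one of the two caps bounded by $c$. For $p=0$, this follows from Lemma 4.2 applied to $\Delta_k^*=t^k\Delta_0^*$. For $p=g\cdot0$, apply that case to $g^{-1}c$.

By compactness there is a partition $\mathcal D$, with $n\ge5$, each of whose members is a proper subdisc of such a disc $D$. Each $D_i^*$ is then properly contained in a cap bounded by $c$. So $c$ is a curve of $F_{\mathcal D}^*$, and it lies in the image of $\lambda$ by Lemma 7.2.

Thus $\lambda$ is an isomorphism of curve complexes. By (T4) it is induced by a homeomorphism $h\colon S\to M$. By equivariance, $\varphi(g)$ and $hgh^{-1}$ agree on every curve of $M$. They are equal by (T4). This proves Theorem A, and Corollary B is the case $M=S$. ∎

## 8. Proof of Theorem C

Both constructions use the circle of geodesics leaving a cusp. This is the conical circle of Bavard and Walker; see [CC1, §2]. The first construction adapts the Denjoy blow-up that Calegari and Chen use for countable groups in [CC1, §5].

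### Part 1

Give $M$ a complete hyperbolic metric whose limit set is all of $\partial\mathbb H^2$. Its isolated ends are then cusps. Lifts of homeomorphisms of $M$ extend to $\partial\mathbb H^2$, and the extensions are unchanged by isotopy [CaCo].

For each cusp $p$, let
$$L_p=(\partial\mathbb H^2\setminus\{\tilde p\})/\mathbb Z$$
be the circle of geodesics leaving $p$. The group $\mathrm{Map}(M)$ acts on $L=\bigsqcup_pL_p$. It preserves the countable dense subset of geodesics that also end in a cusp.

Blow up each point of this subset to an interval. We obtain a finite union of circles $\hat L$, a collapsing map $\pi\colon\hat L\to L$, and an action on $\hat L$ that is affine between inserted intervals. The complement $C$ of the interiors of these intervals is an invariant Cantor set.

Identify a closed neighbourhood $N$ of the cusps with $\hat L\times[0,\infty)$, respecting the orientations of the circles. Each $g\in\mathrm{Map}(M)$ has a representative $f$ with $f(\xi,s)=(g\xi,s)$ on $N$. It is unique up to isotopy relative to $N$ and Dehn twists about the components of $\partial N$.

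We normalize these twists. For each parabolic fixed point $\tilde p$, let $H_{\tilde p}$ be the corresponding component of the preimage of $\partial N$ in $\mathbb H^2$. Lift $\pi$ to maps
$$\tilde\pi\colon H_{\tilde p}\to\partial\mathbb H^2\setminus\{\tilde p\},$$
equivariantly under the deck group. Require the lifts of $f$ to satisfy $\tilde\pi\tilde f=\tilde f\tilde\pi$ on every $H_{\tilde p}$.

For an arbitrary choice of $f$, the two sides are lifts of the same map, so they differ by a power of a primitive parabolic. The exponent depends only on the cusp $p$. A Dehn twist about the corresponding component of $\partial N$ changes it by one. Hence a normalized representative exists and is unique up to isotopy relative to $N$.

A composition of normalized representatives is normalized. We obtain a homomorphism
$$\mathrm{Map}(M)\to\mathrm{Map}(M'),\qquad M'=M\setminus(C\times\{1\}).$$
It is injective, because filling in $C\times\{1\}$ recovers $g$. It is not surjective: its image preserves $C\times\{1\}$, whereas $\mathrm{Map}(M')$ is transitive on non-isolated ends. Since $M'$ is homeomorphic to $M$, part 1 follows. ∎

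### Part 2

Let $X$ be the countable graph whose vertices are the discs of §2, with one edge between $D$ and $D'$ for each disc $D''$ such that $(D,D',D'')$ is a partition.

Separated discs are adjacent. The graph is connected, since for any $D,D'$ we can choose separated discs $B<D^c$ and $B'<D'^c$. It contains a complete graph on five vertices.

The surface $S\setminus D$ is a plane minus a Cantor set. The edges at $D$ correspond to its essential oriented simple arcs from the isolated end to itself: the arc has $D'$ on its left and $D''$ on its right. The conical circle therefore gives a cyclic order on the set $A_D$ of edges at $D$. The group $\Gamma$ preserves these cyclic orders.

The lexicographic cyclic order on $A_D\times\mathbb Q$ is countable and dense. So it labels the gaps of a Cantor set in the boundary of a closed Euclidean disc. Let $Q_D$ consist of the interior of that disc and the open gaps labelled by $A_D\times\{0\}$.

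Each $g\in\Gamma$ induces a homeomorphism $Q_D\to Q_{gD}$: map the gaps affinely according to their labels, extend to the circle, and extend radially. These maps respect composition.

For each edge of $X$, glue its two open gaps by the orientation-reversing affine map. The result is a connected oriented surface $Y$ without boundary, on which $\Gamma$ acts by orientation-preserving homeomorphisms. The pieces and the gluing arcs are contractible, so $H_1(Y)=H_1(X)$ equivariantly.

If $g\ne1$, then $gD\ne D$ for some disc $D$, by (T4). Choose a triangle of $X$ that passes through $D$ and avoids $gD$. Its homology class is moved by $g$. Hence $\Gamma\to\mathrm{Map}(Y)$ is injective.

The complete graph on five vertices embeds in $Y$, so $Y$ is not planar. By Theorem A, it has infinite genus. ∎
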